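\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\pa}{\partial}
\newcommand{\les}{\lesssim}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\hf}{\tfrac12}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
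\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\fF}{\mathfrak F}
\newcommand{\fl}{\mathfrak l}

\begin{document}
\title[Yang-Mills fields on the Kerr black hole]{Time-periodic $SU(2)$ Yang-Mills fields which extract infinite energy from slowly rotating Kerr black holes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every Kerr black hole with small nonzero angular momentum carries a time-periodic solution of the $SU(2)$ Yang-Mills equations which is regular on the future event horizon, has finite energy on hyperboloidal slices, and radiates energy to null infinity at a constant positive rate. Thus the energy bound which holds for all Yang-Mills fields on Schwarzschild is destroyed by an arbitrarily slow rotation, and large solutions need not approach stationary ones. We first construct, by a degree argument, static solutions on Schwarzschild which are not symmetric about a given axis. We then show that they are set into rigid rotation when the black hole spins about this axis, and that they must radiate.
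\end{abstract}
\maketitle

\section{Introduction}

\subsection{General introduction}
We study large solutions of the $SU(2)$ Yang-Mills equations outside a Kerr black hole, and we ask whether they settle down. Solutions exist globally, by the work of Eardley and Moncrief \cite{EM} and its extension to curved space-times by Chru\'sciel and Shatah \cite{CS}. On Schwarzschild, Ghanem and H\"afner \cite{GH} proved a Morawetz estimate and decay for spherically symmetric, purely magnetic fields of small energy. Smallness is needed because there are static solutions. These were described by Bizo\'n, Rostworowski and Zengino\u{g}lu \cite{BRZ} and shown to be unstable by H\"afner and Huneau \cite{HH}. In the picture put forward in \cite{BRZ}, static solutions are the only obstruction to decay. The reason is that a field cannot radiate more than its initial energy.

On Kerr there is no positive conserved energy, and waves can be amplified by superradiance. For linear massless fields the amplification is bounded. This was proved for the wave equation by Dafermos, Rodnianski and Shlapentokh-Rothman \cite{DRS}, and for Maxwell fields and slow rotation by Andersson and Blue \cite{AB}. The Kerr family is also nonlinearly stable, see Klainerman and Szeftel \cite{KS} for slow rotation and the recent papers of Hintz \cite{Hi} and Szeftel \cite{Sz} for the subextremal range. One may therefore expect that a Yang-Mills field on a slowly rotating black hole radiates a finite amount of energy and approaches a stationary solution. In this paper we show that both statements are false.

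Unbounded extraction of energy was known when a confining term is present: a Klein-Gordon mass in the work of Shlapentokh-Rothman \cite{SR}, or a potential in the work of Moschidis \cite{Mo}. The Yang-Mills equations contain no such term. Our mechanism is that of a pulsar. A non-abelian configuration which is not axisymmetric is dragged along by the horizon. It rotates, hence it radiates, hence it lags behind the horizon, and the lag keeps energy flowing out of the hole. Balances of this kind appear in the physics literature for floating orbits \cite{PT}, magnetospheres \cite{BZ} and massive scalar clouds \cite{BGLS}. Static non-spherical hair was found perturbatively by Ridgway and Weinberg \cite{RW} and numerically by Kleihaus and Kunz \cite{KK}. Our symmetry class is modelled on the solutions of \cite{KK} with winding number two, with their axis placed in the equatorial plane. The rotating hairy black holes of \cite{VS,KK2} are stationary and do not radiate.

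The proof has two parts. In Section \ref{sec2} we construct static solutions on Schwarzschild. They stay close to an abelian monopole up to a large radius, and leave it along an oscillating mode, as do the spherical solutions of \cite{BFM,BRZ}. We do not know whether they are nondegenerate, and we prove instead that they have odd degree. In Sections \ref{sec3} and \ref{sec4} we continue them to Kerr. The equation for a rigidly rotating field is of mixed type. Its hyperbolic regions lie near the horizon and near infinity, away from the trapped set, and we treat them with versions of the red-shift and $r^p$ multipliers of Dafermos and Rodnianski \cite{DR1,DR2}. Finally we show that the radiation does not vanish. This is a unique continuation argument from infinity, in the spirit of Rellich's theorem and of Alexakis and Schlue \cite{AS}.

\subsection{The exterior of the Kerr black hole}
Let $M$ be the mass and $a$ the specific angular momentum. We may assume $a\ge0$. The event horizon is at $r_+=M+\sqrt{M^2-a^2}$. In Boyer-Lindquist coordinates $(t,r,\theta,\phi)$ we put
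\[
x=\int_r^\infty\frac{dr}{r^2+a^2},\qquad h=\frac{r^2-2Mr+a^2}{(r^2+a^2)^2},\qquad \Omega=\frac a{r^2+a^2}.
\]
We choose the unit of length so that the horizon is at $x=1$. Then $h=x^2(1-x)(1+O(a^2))$ and $\Omega=ax^2(1+O(a^2))$ are smooth on $[0,1]$. The angular velocity of the horizon is $\Omega_H=\Omega(1)$.

Let $c=1$ in the \emph{outer zone} $x<\hf$ and $c=-1$ in the \emph{inner zone} $x>\hf$. Define
\[
Y=\pa_t+\Omega\pa_\phi,\qquad Z=\pa_x-\frac chY,\qquad e_1=\pa_\theta,\qquad e_2=\frac{\pa_\phi+a\sin^2\theta\,\pa_t}{\sin\theta}.
\]
The Kerr metric is $g=(r^2+a^2\cos^2\theta)\hat g$, where
\[
\hat g^{-1}=h\pa_x^2-h^{-1}Y^2+e_1^2+e_2^2=hZ^2+2cZY+e_1^2+e_2^2 .
\]
The functions $u=t+c\int_{1/2}^xh^{-1}dx$ and $\phi_*=\phi+c\int_{1/2}^x\Omega h^{-1}dx$ are constant along $Z$. In the coordinates $(u,x,\theta,\phi_*)$, the metric $\hat g$ is smooth up to future null infinity $\mathscr I^+=\{x=0\}$ and up to the future horizon $\mathscr H^+=\{x=1\}$.

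\subsection{The $SU(2)$ Yang-Mills equations and the symmetry class}
Let $\tau_1,\tau_2,\tau_3$ be an orthonormal basis of $su(2)$ with $[\tau_1,\tau_2]=\tau_3$ and cyclically. The Yang-Mills equations for a potential $\cA$ with curvature $F$ are
\begin{equation}\label{YM}
\nabla^\mu F_{\mu\nu}+[\cA^\mu,F_{\mu\nu}]=0 .
\end{equation}
They are the same for $g$ and for $\hat g$. Consider the isometries $R:\phi\mapsto\phi+\pi$ and $S:\theta\mapsto\pi-\theta$, and the automorphisms
\[
\hat R=\operatorname{diag}(1,-1,-1),\qquad \hat S=\operatorname{diag}(-1,-1,1)
\]
of $su(2)$. An $su(2)$-valued form $f$ is \emph{admissible} if $R^*f=\hat Rf$ and $S^*f=\hat Sf$. All potentials and their variations will be admissible. Gauge transformations take values in $SO(3)$ and commute with these two symmetries. We will often use two facts.
\begin{itemize}
\item The $\tau_1$-component $f_\parallel$ of an admissible form has only even Fourier modes in $\phi$. The remaining part $f_\perp$ has only odd modes.
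\item An admissible function on $S^2$ has mean zero. On the equator it is parallel to $\tau_3$ and odd under $R$, so it vanishes somewhere. Hence the covariant derivative $d_A=d+[A,\cdot]$ is injective on such functions, for every connection $A$ on $S^2$.
\end{itemize}
We write $\dv_Ab=-d_A^*b=\dv b+[A\cdot b]$ for a one-form $b$, and $\Delta_A=\dv_Ad_A$. The orthogonal projection onto $\ker\dv_A$ is $\Pi_A=1-d_A\Delta_A^{-1}\dv_A$.

\subsection{The reduced system}
Let $0\le\omega\le\Omega_H$. We look for potentials invariant under $\pa_t+\omega\pa_\phi$. Invariant functions depend only on $(x,\theta,\phi_*-\omega u)\in[0,1]\times S^2$, and we call the last variable $\phi$ again. On them $Z=\pa_x$, which we denote by a prime, and $Y=(\Omega-\omega)\pa_\phi$. The fields $e_1,e_2$ act as an orthonormal frame of the smooth metric
\[
\gamma=d\theta^2+(1-a\omega\sin^2\theta)^{-2}\sin^2\theta\,d\phi^2 .
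\]
Operators and integrals on $S^2$ refer to $\gamma$. The volume density of $\hat g$ with respect to $du\,dx\,d\mathrm{vol}_\gamma$ is $\kappa=(1-a\omega\sin^2\theta)/(1-a\Omega\sin^2\theta)$.

We work in the gauge $\cA(Z)=0$. The unknowns are $\Phi=\cA(Y)$ and the connection $A(x)$ on $S^2$ with components $\cA(e_i)$. The fields $e_i$ commute with $Y$ and $Z$, while $[Z,Y]=\Omega'\pa_\phi$ and $[e_1,e_2]=-\cot\theta\,e_2+2a\cos\theta\,\pa_t$ lie in the span of $Y,e_1,e_2$. The curvature components are therefore
\begin{align*}
\alpha&=F(Z,e_\cdot)=A',&\rho&=F(Z,Y)=\Phi'+ax\,\fl(A,\Phi),\\
\beta&=F(Y,e_\cdot)=YA-d_A\Phi,&\sigma&=F(e_1,e_2)=*F_A+a\,\fl(A,\Phi).
\end{align*}
Here $\fl$ stands for any linear expression with real axisymmetric coefficients which are smooth uniformly in $a$ and $\omega$. The Lagrangian is $\hf\kappa(h|\alpha|^2+2c\la\alpha,\beta\ra-|\rho|^2+|\sigma|^2)$. Let $D_Y=Y+[\Phi,\cdot]$. Varying $A$, $\Phi$ and $\cA(Z)$, we find that \eqref{YM} is equivalent to
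\begin{align}
(\kappa(h\alpha+c\beta))'+c\kappa D_Y\alpha-d_A^*(\kappa*\sigma)&=a\,\fl(\rho,\sigma)+\cC,\label{E1}\\
(\kappa\rho)'+c\dv_A(\kappa\alpha)&=a\,\fl(\rho,\sigma),\label{E2}\\
\cK:=\dv_A(\kappa(h\alpha+c\beta))-\kappa D_Y\rho&=0\label{E3}
\end{align}
with $\cC=0$, together with the matching condition
\begin{equation}\label{match}
A,\ \Phi,\ \Phi'\ \text{ and }\ h\alpha+c\beta\ \text{ are continuous at }x=\hf .
\end{equation}
A current $\cC$ will be used in the construction and removed at the end. Since $\beta'=D_YA'+Y'A-d_A\Phi'$, the first two equations can be written as
\begin{equation}\label{Eexp}
\begin{split}
(hA')'+2cD_YA'-c\,d_A\Phi'-d_A^*F_A&=a\cR_1+\kappa^{-1}\cC,\\
\Phi''+c\dv_AA'&=a\cR_2 .
\end{split}
\end{equation}
Here $\cR_1$ is a polynomial with smooth coefficients in $A,\Phi,\nabla A,\nabla\Phi,\Phi',hA'$, at most linear in the derivatives, and $\cR_2=\fl(A',\Phi',A,\Phi,*F_A)$. From now on $\nabla$ denotes angular derivatives.

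\subsection{Energy identities}
Let $T_{\mu\nu}$ be the Yang-Mills energy-momentum tensor. Let $\Sigma_0$ be a smooth axisymmetric hypersurface joining $\mathscr H^+$ to $\mathscr I^+$, spacelike up to the boundary for $\hat g$, and let $\Sigma_t$ be its translates under $\pa_t$. We denote by $E(t)$ the nondegenerate energy on $\Sigma_t$. This is the flux of $T_{\mu\nu}X^\nu$, where $X$ is stationary, axisymmetric, timelike up to the horizon and equal to $\pa_t$ for large $r$. By conformal invariance,
\begin{equation}\label{energy}
E(t)\les\int_0^1\!\!\int_{S^2}\big(|\alpha|^2+|\beta|^2+|\rho|^2+|\sigma|^2\big).
\end{equation}
The energy radiated through $\mathscr I^+$ per unit time, and the outward flux of angular momentum, are
\[
\cP=\int_{x=0}\kappa|\beta|^2,\qquad
\cJ(x)=\int_{S^2}\kappa\big(\la\rho,\pa_\phi\Phi\ra-\la h\alpha+c\beta,\pa_\phi A\ra\big).
\]

\begin{lemma}\label{lemflux}
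Assume \eqref{E1}, \eqref{E2}, \eqref{match} and $\dv_A\cC=0$. Then $\cK$ does not depend on $x$. If $\cK=0$, and $h\alpha=0$ at $x=0$ and $x=1$, then
\begin{equation}\label{flux}
\cJ'=-\int_{S^2}\la\cC,\pa_\phi A\ra,\qquad \omega\cJ(0)=\cP,\qquad(\Omega_H-\omega)\cJ(1)=\int_{x=1}\kappa|\beta|^2 .
\end{equation}
\end{lemma}
\begin{proof}
The Noether identities for gauge transformations and for rotations give $\cK'=\dv_A\cC$ and the formula for $\cJ'$. Both $\cK$ and $\cJ$ are continuous by \eqref{match}. At $x=0$ and $x=1$ we insert $YA=\beta+d_A\Phi$ and integrate by parts. This gives $(\omega-\Omega)\cJ=c\int\kappa|\beta|^2-\int\la\cK,\Phi\ra$.
\end{proof}

\subsection{Main result}
\begin{theorem}\label{main}
For every integer $n\ge2$ there are $\epsilon,C>0$ with the following property. If $0<|a|\le\epsilon M$, then \eqref{YM} has a solution $\cA$ of class $C^n$ on the exterior of the Kerr black hole, including the future event horizon, such that:
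\begin{enumerate}
\item $\cA$ is invariant under $\pa_t+\omega\pa_\phi$, where $0<1-\omega/\Omega_H\le Ca^2/M^2<1$. In particular $\cA$ is periodic in time.
\item $\cA$ is not stationary, even up to gauge transformations.
\item The energy $E(t)$ is finite and independent of $t$.
\item The energy radiated through $\mathscr I^+$ between $\Sigma_0$ and $\Sigma_t$ is $\cP t$, where
\[
0<\cP\le Ca^4/M^6 .
\]
\end{enumerate}
\end{theorem}

The time translates of $\cA$ are its rotations. We therefore obtain:

\begin{corollary}
On every Kerr black hole with $|a|/M$ small and nonzero, there are finite energy Yang-Mills data on $\Sigma_0$ whose evolution radiates infinite energy, and does not converge to a stationary solution along any sequence of times, modulo gauge.
\end{corollary}

\begin{remark}
\begin{enumerate}
\item For $a=0$ the radiated energy is at most a constant times $E(0)$, for every solution.
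\item As in \cite{BRZ}, energy is measured on hyperboloidal slices. A slice reaching spatial infinity also meets all the radiation emitted in the past, so it carries infinite energy.
\item The solutions are large, and we expect them to be unstable. The theorem says nothing about generic data, fast rotation, or the back-reaction on the metric.
\end{enumerate}
\end{remark}

\section{Static solutions on the Schwarzschild black hole}\label{sec2}
In this section $a=\omega=0$ and $\Phi=0$. A \emph{Jacobi field} is a solution of the linearized static equations which is regular at the horizon and decays at infinity as in Lemma \ref{lemends}(1) below.

\begin{proposition}\label{static}
There are a manifold $\cN$ of some dimension $N$, a continuous map $\mu=(\mu_1,\dots,\mu_N):\cN\to\R^N$ with compact zero set $\cS$ and odd degree, a continuous function $\mu_0$ vanishing on $\cS$, and a function $0\le\zeta\in C_0^\infty((0,\hf))$, with the following properties. To each $y\in\cN$ correspond one-forms $B(x),k_1(x),\dots,k_N(x)$ on $S^2$, smooth for $0<x\le1$, such that:
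\begin{enumerate}
\item With $k_0=\zeta\Pi_B\pa_\phi B$,
\[
(hB')'-d_B^*F_B=\sum_{i=0}^N\mu_ik_i,\qquad \dv_BB'=0,\qquad\dv_Bk_i=0 .
\]
The $k_i$ are supported in a fixed compact subset of $(0,\hf)$.
\item $B(0)=0$, and $B,B',B''$ are in $L^2(dx)$ with all their derivatives in $x\pa_x$ and $\nabla$. The forms $B,k_i$ are determined by $y$ up to a rotation and a constant gauge transformation. Locally they can be chosen continuous in $y$ for these norms.
\item Let $y\in\cS$. Then $B$ is irreducible on every open set, $k_0\ne0$, and $\Pi_B\pa_\phi B\neq0$ at $x=1$. A Jacobi field orthogonal to $k_0,\dots,k_N$ is pure gauge.
\end{enumerate}
\end{proposition}

\subsection{Yang-Mills fields on the sphere}
Let $V(A)=\hf\int_{S^2}|F_A|^2$ and $V_*=8\pi$. The \emph{slice} at a critical point $A$ is $\ker\dv_A$.

\begin{lemma}\label{lemsphere}
The critical values of $V$ in $[0,V_*]$ are $0$ and $V_*$. Every flat connection is gauge equivalent to $0$, where the Hessian is $\ge2$ on the slice. There is a critical point $A_*$ with $V(A_*)=V_*$ whose Hessian on the slice is $-2$ on a plane $\cV$ and $\ge2$ on $\cV^\perp$. The stabilizer of $A_*$ has order two and acts on $\cV$ by $\pm1$. Rotations in $\phi$ act on $\cV$ with weight one.
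\end{lemma}
\begin{proof}
At a non-flat critical point, $*F_A=n\mathbf n$, where $\mathbf n:S^2\to S^2$ is parallel and $n=|\deg\mathbf n|$. Thus $V=2\pi n^2$. Admissibility gives
\begin{equation}\label{nsym}
\mathbf n\circ R=\hat R\mathbf n,\qquad\mathbf n\circ S=-\hat S\mathbf n .
\end{equation}
So $\mathbf n$ maps the equator to the circle orthogonal to $\tau_3$. Its winding number there is zero, because $\hat R$ reverses this circle. The image of each hemisphere then has the same signed area, which lies in $4\pi\mathbb Z$. Hence $n$ is even.

In a parallel frame of a flat connection, $R$ and $S$ act by commuting involutions with no common fixed vector. Such a pair is conjugate to $(\hat R,\hat S)$. The Hessian at $0$ is the Hodge Laplacian.

Let $(\theta_1,\phi_1)$ be polar coordinates about an equatorial axis, with $\phi_1=0$ in the equatorial plane. The map $\mathbf n=\cos\theta_1\,\tau_2+\sin\theta_1(\cos2\phi_1\,\tau_1+\sin2\phi_1\,\tau_3)$, smoothed at $\theta_1=0,\pi$, satisfies \eqref{nsym} and has degree $\pm2$. Let $A_*=-[\mathbf n,d\mathbf n]+(*d\chi)\mathbf n$, with the real function $\chi$ chosen so that the curvature is constant. This is the homogeneous monopole with $n=2$.

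The gauge-fixed Hessian at $A_*$ has the eigenvalues $l(l+1)$ along $\mathbf n$ and $l(l+1)-4$ orthogonally to $\mathbf n$, with $l\ge1$. The eigenspace for $-2$ is one complex representation of spin one \cite{BN}. The homogeneous lift of the rotation by an angle $\varphi$ turns $\mathbf n^\perp$ over the north pole by $\pm2\varphi$. Therefore the given lift of $R$ is the homogeneous lift composed with $-1$ on $\mathbf n^\perp$, and it selects the weights $m=\pm1$. The reflection $S$ is antilinear and exchanges them. This leaves a real plane. Among the rotations about $\mathbf n$, only $\pm1$ commute with $S$.
\end{proof}

\subsection{The two ends}
Let $T$ be large and put $x=\cosh^{-2}\frac{s+T}2$, $s\ge-T$. Static solutions are the connections on the cylinder which are critical for $\int w\,(\hf\|F_s\|^2+V)\,ds$. Here $F_s=F(\pa_s,\cdot)$, the norm is that of $L^2(S^2)$, and $w=w_T=\frac14e^T\sqrt h$. In a gauge with no $ds$ component the equations are
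\begin{equation}\label{stat}
(wA_s)_s=w\,d_A^*F_A,\qquad\dv_AA_s=0 .
\end{equation}
We have $w_T=e^{-s}(1+O(e^{-s-T}))$. The limit $w_\infty=e^{-s}$, $s\in\R$, corresponds to flat $\R^3\setminus\{0\}$. Near $0$ or $A_*$ we choose the gauge on each sphere so that $A=b$ or $A=A_*+b$, with $b$ in the slice. Let $\nu=\sqrt7/2$.

\begin{lemma}\label{lemends}
For $T=\infty$ and for $T$ in a suitable sequence tending to infinity, the following holds for small $b_0\in H^{19/2}(S^2)$ in the relevant slice.
\begin{enumerate}
\item Near $0$ there is a unique small solution on $s\ge\ell$ with $b(\ell)=b_0$ and $b\in e^{-(s-\ell)/2}H^{10}$. For $s\ge\ell+1$ it satisfies $b=e^{-s}b_1+O(e^{-7s/4})$ with all derivatives.
\item Let $T=\infty$ and let $\eta\in\cV$ be small. Near $A_*$ there is a unique small solution on $s\le0$ with $b(0)=b_0$ and, for some $\xi\in\cV$,
\[
b-b_{\rm lin}\in e^{3s/4}H^{10},\qquad b_{\rm lin}=e^{s/2}(\xi\cos\nu s+\eta\sin\nu s).
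\]
Every solution which stays close to $A_*$ for $s\le0$ is of this form.
\item Let $T<\infty$. Near $A_*$ there is a solution on $[-T,0]$, regular at the horizon, with $b(0)=b_0$. The $\cV$-component of $e^{T/2}b(-T)$ tends to a fixed nonzero multiple of $\xi(b_0,0)$ as $T\to\infty$.
\end{enumerate}
The linearized problems are uniquely solvable in the same classes. The solutions depend analytically on $(b_0,\eta)$. Let $\cD^+_T$ and $\cD^-_T$ be their values $F_s(\ell)$ and $F_s(0)$. Then $\cD^+_T\to\cD_\infty^+$ and $\cD^-_T\to\cD^-_\infty(\cdot,0)$ in $C^1$.
\end{lemma}
The proof is given in Appendix \ref{app}. We call $(\xi,\eta)$ the \emph{amplitude}. On gauge classes it is defined up to sign.

\subsection{The degree of the flat problem}
Until Section \ref{endstatic} we take $T=\infty$. For a solution of \eqref{stat},
\[
H=V-\hf\|F_s\|^2\quad\text{satisfies}\quad H_s=-\|F_s\|^2 .
\]
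Fix $0\le\zeta_0\in C_0^\infty((2,3))$ of integral one, and let $\bar H=\int\zeta_0H\,ds$.

Consider pairs $(\mathbf A,\eta)$ modulo gauge, where $\mathbf A$ is an $H^{10}$ connection on $[0,\ell]\times S^2$ whose boundary values lie in the neighborhoods of Lemma \ref{lemends}. For $0\le t\le1$ let
\[
\fF_t(\mathbf A,\eta)=\big(d_{\mathbf A}^*(wF),\ F_s(0)-\cD^-_\infty,\ F_s(\ell)-t\cD^+_\infty\big).
\]
For $t=0$ we do not restrict the boundary value at $\ell$. Through the first variation formula, we regard $\fF_t$ as a linear form on variations of $\mathbf A$ which vanishes on gauge directions. It is an analytic section over the manifold of irreducible configurations.

At fixed $\eta$ it is Fredholm of index zero. Indeed, in Coulomb gauge its linearization differs by small and by compact terms from a self-adjoint elliptic problem, whose boundary operator on coclosed tangential forms is the outward derivative plus a nonnegative multiple of $\sqrt{-\Delta}$. With $\eta$ free the index is two. The zeros of $\fF_1$ are solutions on $\R\times S^2$ which go from $A_*$ to $0$. We call them \emph{heteroclinics}.

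We use the mod $2$ degree in the following standard form, compare \cite{Sm,Ta}. Take a rotation equivariant Fredholm section of index one, and a compact isolated part of its zero set on which the rotations $\R/\pi\mathbb Z$ act freely. Subtract $\sum\mu_iK_i$, where the finitely many equivariant sections $K_i$ span the cokernels. The zeros of the enlarged section, modulo rotations, form a manifold whose dimension is the number of the $\mu_i$. The degree is the Brouwer degree of $(\mu_i)$ on this manifold. It is independent of the $K_i$, additive, and invariant under homotopies with compact zero set.

\begin{lemma}\label{lemfree}
Let a solution tend to $A_*$ as $s\to-\infty$, and let $V<V_*$ on some sphere. Then it is irreducible, and only the rotations by $0$ and $\pi$ preserve its gauge class.
\end{lemma}
\begin{proof}
A parallel unit section would have degree $\pm2$, which forces $V\ge V_*$ on every sphere. Suppose that a lift $\hat r$ of the rotation by $\varphi$ preserves the solution. On a closed surface the Yang-Mills heat flow converges to a critical point \cite{Ra}, and it preserves symmetries. Starting from a sphere with $V<V_*$, we obtain a flat connection preserved by $\hat r$. In a parallel frame $\hat r$ is a constant matrix commuting with $\hat R$ and $\hat S$. So $\hat r^2$ acts trivially over the north pole. Since $\hat r$ also preserves $A_*$, this action is a rotation by $\pm4\varphi$. Hence $\varphi\in\frac\pi2\mathbb Z$. If $\varphi=\pm\frac\pi2$, irreducibility shows that $\hat r^2$ is the given lift of $R$. But that lift is not trivial over the pole.
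\end{proof}

\begin{lemma}\label{lemdeg}
Let $\delta_0>0$ be small. The set $\cZ$ of heteroclinics with $\bar H=V_*-\delta_0$ is compact. For all large $\ell$ the section $(\fF_1,\bar H-V_*+\delta_0)$ has odd degree.
\end{lemma}
\begin{proof}
We use Uhlenbeck compactness \cite{Uh,Ma,We}. In dimension three, Yang-Mills connections of bounded energy are compact in $C^\infty$ modulo gauge, in the interior and up to a boundary on which $F_s=0$. Where the energy is small, the potential in Coulomb gauge is controlled by the energy and the Dirichlet data. The weight $w$ is absorbed by a conformal change of the metric. The gauge transformations can be taken admissible, since nearby actions of a finite group are conjugate.

Consider a heteroclinic, or a zero of $\fF_t$ continued to $s\le0$. We have $H(-\infty)=V_*$. On a heteroclinic $H\ge H(+\infty)=0$. On a zero of $\fF_t$ we have $H(\ell)\ge V-\hf\|\cD^+_\infty\|^2\ge0$, by the same monotonicity on the outer end. Thus in both cases $0\le H\le V_*$ and $\int\|F_s\|^2ds\le V_*$, and the energy on unit intervals is bounded. By compactness, in the middle of an interval on which $\int\|F_s\|^2$ is small, the solution is close to a critical point of $V$ with value near $H$.

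If $\bar H\ge V_*-\delta_0$, then $\int_{-\infty}^2\|F_s\|^2\le\delta_0$. Since $A_*$ is nondegenerate, the solution stays close to $A_*$ for $s\le0$.

If $\bar H=V_*-\delta_0$, then $H\le V_*-\delta_0$ for $s\ge3$. Given $\varepsilon>0$, an interval with sufficiently small $\int\|F_s\|^2$ occurs before some $\ell_0(\varepsilon)$. By Lemma \ref{lemsphere} the solution is close to $0$ there. From then on $H$ and $\int\|F_s\|^2$ are small, so the curvature is $O(\varepsilon)$ in $L^2$ on all later unit intervals. This proves that $\cZ$ is compact.

For a zero of $\fF_t$, let $\varepsilon_0$ be the size of the neighborhood in Lemma \ref{lemends}. The elliptic estimate for the problem linearized at $0$ gives $\|\mathbf A\|_{H^{10}}\les\varepsilon+\varepsilon_0\|\mathbf A\|_{H^{10}}$ on $[\ell-1,\ell]$, uniformly in $t$. So the boundary value stays well inside that neighborhood. The same estimate for differences gives compactness up to $s=\ell$.

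We may therefore deform $t$ from $1$ to $0$. Then, keeping $\ell$ fixed, we decrease $\delta_0$ to an arbitrarily small $\delta>0$. Lemma \ref{lemfree} applies throughout, because $V=H<V_*$ at $s=\ell$ when $t=0$. As $\delta\to0$ the zeros converge to the constant solution $A_*$, by unique continuation.

At the constant solution the kernel of $D\fF_0$ is the plane of those $b_{\rm lin}$ with $\pa_sb_{\rm lin}(\ell)=0$. Its dimension equals the index, so the zeros near $A_*$ form a disc. On this disc
\[
V_*-\bar H=\int\zeta_0\big(\|b_{\rm lin}\|^2+\hf\|\pa_sb_{\rm lin}\|^2\big)ds+\text{higher order terms}.
\]
A small level set is a single orbit of the rotations, and it is cut out transversally.
\end{proof}

\subsection{The amplitude}
Let $I=\|\xi\|^2+\|\eta\|^2$, and let $\mathrm j$ be the generator of the rotations of $\cV$. The angular momentum flux $w\la F_s,\pa_\phi A\ra$ is constant along solutions. It equals $\nu\la\eta,\mathrm j\xi\ra$ on the inner end and $0$ on the outer end. Since the energy on $[0,\ell]$ is rotation invariant,
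\begin{equation}\label{torque}
\la\fF_1(\mathbf A,\eta),\pa_\phi\mathbf A\ra=\nu\la\eta,\mathrm j\xi\ra .
\end{equation}
For a heteroclinic, $\xi$ and $\eta$ are therefore parallel. If $I>0$ we define $\vartheta\in\R/\pi\mathbb Z$ by $(\xi,\eta)=(\xi_0\cos\vartheta,\xi_0\sin\vartheta)$. The translation $A(\cdot)\mapsto A(\cdot+s_0)$ changes $(I,\vartheta)$ into $(e^{s_0}I,\vartheta-\nu s_0)$.

Locally $\cZ$ is a finite-dimensional real analytic set, so it has finitely many components. We cannot exclude heteroclinics with zero amplitude, but they do not contribute to the degree.

\begin{lemma}\label{lemamp}
The set $\cZ_0=\cZ\cap\{I=0\}$ is a union of components of $\cZ$, and it has degree zero. On every other component, $\vartheta+\nu\log I$ is constant.
\end{lemma}
\begin{proof}
For a solution of $\fF_1=\lambda\,d\bar H$ with $\lambda\in\R$ small, extended to $\R\times S^2$, define the renormalized energy
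\[
\cE=\lim_{s_1\to-\infty}\Big(\int_{s_1}^\infty e^{-s}\big(\hf\|F_s\|^2+V-V_*\big)ds+\hf e^{-s_1}\la b_{\rm lin},\pa_sb_{\rm lin}\ra(s_1)\Big).
\]
The limit exists by Lemma \ref{lemends}. In its first variation the boundary term is $\hf e^{-s}(\la b_{\rm lin},\pa_s\delta b_{\rm lin}\ra-\la\pa_sb_{\rm lin},\delta b_{\rm lin}\ra)$. Hence
\begin{equation}\label{dE}
\delta\cE=\lambda\,\delta\bar H+\tfrac\nu2\big(\la\xi,\delta\eta\ra-\la\eta,\delta\xi\ra\big).
\end{equation}
For an infinitesimal translation we have $\delta\cE=\cE$, $\delta\xi=\hf\xi+\nu\eta$ and $\delta\eta=\hf\eta-\nu\xi$. We obtain
\begin{equation}\label{poho}
\cE=\lambda\dot H-\tfrac{\nu^2}2I,\qquad\dot H=\int\zeta_0H_s\,ds .
\end{equation}
On $\cZ$ we have $\dot H<0$ by unique continuation. So this also holds near $\cZ$.

Consider the analytic set $\{\fF_1=\lambda\,d\bar H,\ \bar H=V_*-\delta_0\}$. Suppose that its points with $\lambda\ge0$ and $\lambda+I>0$ accumulate at $\cZ_0$. By the curve selection lemma \cite{Lo}, there is an analytic arc of such points, with parameter $\tau>0$, which starts on $\cZ_0$. At $\tau=0$ we have $\cE=0$. If $I\equiv0$ on the arc, then $\cE\equiv0$ by \eqref{dE}, and $\lambda\equiv0$ by \eqref{poho}. This is a contradiction. Otherwise $(\xi,\eta)=\tau^m(\xi_m,\eta_m)+O(\tau^{m+1})$ with a nonzero leading term. The leading terms cancel in \eqref{dE}, so $\cE=O(\tau^{2m+1})=o(I)$. But \eqref{poho} gives $\cE\le-\nu^2I/2$, again a contradiction.

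Taking $\lambda=0$, we see that $\cZ_0$ is open in $\cZ$. Taking $\lambda>0$, we see that a small equivariant perturbation removes all zeros near $\cZ_0$.

Finally, along an analytic arc in $\cZ\setminus\cZ_0$, \eqref{dE} and \eqref{poho} give $-\nu\,dI=I\,d\vartheta$. Nearby points of $\cZ$ are joined by such arcs.
\end{proof}

\subsection{End of the proof of Proposition \ref{static}}\label{endstatic}
For each component of $\cZ\setminus\cZ_0$, choose $I_0>0$ smaller than the values of $I$ on it, such that its translates with $I=I_0$ have $\vartheta=0$. This is possible by Lemma \ref{lemamp}. Take $\ell$ so large that these translates, and all intermediate ones, are zeros of $\fF_1$. By Lemmas \ref{lemdeg} and \ref{lemamp}, one of the components has odd degree. Let $\cS_\infty$ be the set of its translates with $I=I_0$. On $\cS_\infty$ we have $\eta=0$ and $\xi\ne0$.

Both $V_*-\delta_0-\bar H$ and $\log(I/I_0)$ increase strictly under translation. So we can deform one linearly into the other without changing the degree. Near $\cS_\infty$ we have $\vartheta=-\nu\log(I/I_0)$ on the zeros of $\fF_1$. Hence $(\fF_1,\la\eta,\xi\ra)$ has odd degree at $\cS_\infty$.

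On $\{\eta=0\}$ the section $\fF_1$ is the differential of $\cE$, by the computation giving \eqref{dE}. So its cokernel at a zero is dual to its kernel. Suppose that an element of the kernel is orthogonal to all tangential forms $k$ with $\dv_Ak=0$ supported in some open interval. On that interval it is gauge equivalent to $f\,ds$, and the linearized constraint gives $\Delta_Af=0$. Thus it is pure gauge there, and everywhere by unique continuation.

Consequently we can span the cokernels along $\cS_\infty$ by finitely many sections $K_0,\dots,K_N$ of this type, supported in $0<s<\ell$. To construct one near an orbit, transport a smooth form by a local slice for the gauge group and the rotations, apply $\Pi_A$, and cut off. We include $K_0=\zeta_0\Pi_A\pa_\phi A$. It is nonzero by Lemma \ref{lemfree} and the argument just given.

On the manifold $\{\fF_1=\sum_0^N\mu_iK_i\}$ modulo rotations, the map $(\mu_0,\mu,\la\eta,\xi\ra)$ has odd degree. Where $\mu=0$, \eqref{torque} shows that $\mu_0$ is a multiple of $\la\eta,\mathrm j\xi\ra$ by a factor of fixed sign. So $(\mu,\eta)$ has odd degree. The equation $\eta=0$ is transverse, and it defines a manifold $\cN_\infty$ of dimension $N$ on which $\mu$ has odd degree.

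Now replace $w_\infty$ and $\cD^\pm_\infty$ by $w_T$ and $\cD_T^\pm$, with $T$ large and fixed. By Lemma \ref{lemends} this is a $C^1$-small perturbation of $\fF_1|_{\eta=0}$. It deforms a neighborhood of the zero set in $\cN_\infty$ into a manifold $\cN$, on which $\mu$ has compact zero set and odd degree. The perturbed section is the differential of the Schwarzschild energy, which is rotation invariant. So $\mu=0$ implies $\mu_0=0$.

Each point of $\cN$ extends to the whole exterior by Lemma \ref{lemends}, and it is smooth by elliptic regularity. Let $B$ be its expression in the gauge with no $ds$ component and $B(0)=0$. Let $k_i$ be $K_i$, multiplied by the factor that comes from changing $s$ to $x$. The expansion in Lemma \ref{lemends}(1) gives $B=xB_1+O(x^{7/4})$. This proves (1) and (2).

Irreducibility is an open condition, and a static solution is analytic in a suitable gauge, so $B$ is irreducible on every open set. By Lemma \ref{lemends}(3), the connection on the horizon has a nonzero $\cV$-component, so $\Pi_B\pa_\phi B\ne0$ there. By unique solvability on the ends, the Jacobi fields modulo gauge are the kernel of the linearized section. This proves (3). \qed

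\section{The linear estimates on the Kerr black hole}\label{sec3}
Periodic non-abelian radiation carries a flux of colour, and for this reason we cannot impose $\Phi=0$ on $\mathscr I^+$. We write
\[
\Phi=\omega\psi+p,\qquad p(0)=0,\qquad Y_\psi=Y+\omega[\psi,\cdot],
\]
where $\psi$ is an axisymmetric admissible function on $S^2$. It is parallel to $\tau_1$, so $[\psi,\cdot]$ acts only on odd Fourier modes. The operator $Y_\psi$ is skew-adjoint on each sphere. We keep $\psi$ in the linear operator, since treating it as an error would lose a derivative. In this section $k\ge12$ is fixed, and $a$ and $\|\psi\|_{H^{k+1}}$ are small. All constants are uniform in $a$, $\psi$ and $\omega\in[0,\Omega_H]$.

\subsection{Function spaces}
Let $D=x\pa_x$. Let $\|f\|_k$ be the sum, over the two zones, of the $L^2(dx\,d\mathrm{vol}_\gamma)$ norms of the derivatives of order at most $k$ in $D$ and $\nabla$. Let $|\cdot|_k$ be the norm of $H^k(S^2)$. We put
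\[
\|f\|_{\cH^k}=\|f\|_k+\|f'\|_{k-1}.
\]
Away from $x=0$ this is the usual $H^k$ norm on each zone. It bounds the derivatives of order $k-1$ in $L^\infty_xL^2$, and those of order $k-3$ in $L^\infty$. By the Leibniz rule, $\cH^k$ is an algebra and $\|fg\|_k\les\|f\|_{\cH^{k+1}}\|g\|_k$. We also have
\begin{equation}\label{hardy}
\|xf'\|_{\cH^k}\les\|f\|_{\cH^{k+1}},\qquad\|p/x\|_{\cH^k}\les\|p'\|_{\cH^k}.
\end{equation}
The second inequality follows from $p/x=\int_0^1p'(tx)dt$.

Let $\Delta=d\dv-d^*d$ on one-forms and $\Lambda=\sqrt{-\Delta}$, so that $\Lambda^2\ge2-O(a)$. We write $U=U^{\rm ex}+U^{\rm co}$ for the Hodge decomposition, and $\iota U=U^{\rm co}-U^{\rm ex}$.

\subsection{A wave equation}
\begin{lemma}\label{lemwave}
The problem
\begin{gather*}
(hU')'+2cY_\psi U'+\Delta U=f,\\
U(\hf+)=\iota U(\hf-),\qquad hU'(\hf+)=\iota hU'(\hf-)-j
\end{gather*}
has a unique solution in $\cH^{k+1}$. With $[f]=\|f\|_{k-1}+\|f'\|_{k-1}$, it satisfies
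\[
\|U\|_{\cH^{k+1}}+\omega\|\pa_\phi U'\|_{\cH^{k-1}}+|U(0)|_{k+1}+|U(\hf\pm)|_{k+1}+|U'(\hf\pm)|_k\les[f]+|j|_k .
\]
\end{lemma}
\begin{proof}
The derivative $U'$ solves $\cM U'=f'$, where $\cM v=(hv)''+2c(Y_\psi v)'+\Delta v$. We use multipliers proportional to $v'$, for which the term $Y_\psi v'$ drops out.

\emph{Step 1: null infinity.} Let $v$ be supported in $x\le x_1$, with $x_1$ small. Up to terms with a factor $x$, we have $(hv)''=(D^2+3D+2)v$. Integration by parts gives
\[
\la(D^2+3D+2+\Delta)v,Dv\ra=\tfrac52\|Dv\|_0^2+\hf\|\Lambda v\|_0^2-\|v\|_0^2\ge\hf\|Dv\|_0^2+\tfrac15\|\Lambda v\|_0^2 .
\]
Here one half of $\|v\|_0^2$ is estimated by Hardy's inequality $\|v\|_0\le2\|Dv\|_0$, and the other half by $\Lambda^2\ge2-O(a)$. Since $Y'=O(ax)\pa_\phi$, we get $\|v\|_1^2\les\la\cM v,Dv\ra$.

For $i+m\le k-1$ let $v_{im}=\Lambda^iD^mv$. Since $(D+1)\pa_x=\pa_xD$, the difference between $\cM v_{im}+mDv_{im}$ and $\Lambda^i(D+1)^m\cM v$ consists of the following terms:
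\begin{itemize}
\item if $m\ge1$, multiples of $\Lambda^{i+2}D^lv$ with $l<m$ and of $\Lambda^iD^lv$ with $l\le m$;
\item terms of size $O(x_1)\|v\|_k$;
\item the commutator of $\Lambda^i$ with $\psi$, of size $O(|\psi|_{k+1})\,\omega\|\pa_\phi v'\|_{k-2}$.
\end{itemize}
The term $mDv_{im}$ has a good sign, and the first group is controlled by induction on $m$. Moreover the equation itself gives
\[
\omega\|\pa_\phi v'\|_{k-2}\les\|\cM v\|_{k-2}+\|v\|_k+|\psi|_{k+1}\,\omega\|\pa_\phi v'\|_{k-2}.
\]
Absorbing the small terms, we obtain
\begin{equation}\label{scri}
\|v\|_k+\omega\|\pa_\phi v'\|_{k-2}\les\|\cM v\|_{k-1}.
\end{equation}

\emph{Step 2: the horizon.} Let $\mathsf y=1-x$, and let $v$ be supported in $\mathsf y\le\mathsf y_1$, with $\mathsf y_1$ small. For $i+m\le k-1$ let $\tilde v=\Lambda^i\pa_{\mathsf y}^mv$. Then
\[
h\tilde v_{\mathsf{yy}}+(m+2)h_{\mathsf y}\tilde v_{\mathsf y}+2Y_\psi\tilde v_{\mathsf y}+\Delta\tilde v=\Lambda^i\pa_{\mathsf y}^m\cM v+O_{L^2}\big(a\|v\|_k+\|v\|_{k-1}\big).
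\]
We multiply by $(\mathsf y+\varepsilon)\tilde v_{\mathsf y}$ with $\varepsilon\ge0$. The boundary term has a good sign, and the left side gives at least
\[
\int\Big(\big((m+\tfrac32)h_{\mathsf y}(\mathsf y+\varepsilon)-\hf h\big)|\tilde v_{\mathsf y}|^2+\hf|\Lambda\tilde v|^2\Big)\ge\hf\int\big((\mathsf y+\varepsilon)|\tilde v_{\mathsf y}|^2+|\Lambda\tilde v|^2\big).
\]
We have $\|v\|_{k-1}\les\mathsf y_1\|v\|_k$. Taking first $\varepsilon=1$ and then $\varepsilon=0$, we get, uniformly in $\mathsf y_1$,
\begin{equation}\label{hor}
\|v\|_k\les\|\cM v\|_{k-1},\qquad\|\nabla v\|_{k-1}\les\mathsf y_1^{1/2}\|\cM v\|_{k-1}.
\end{equation}

\emph{Step 3: the middle region.} Let $\mathcal I\Subset\mathcal I'\Subset(0,1)$ be intervals containing $\hf$. Move the $\psi$ term to the right side, and replace $U$ by $\iota U$ in the inner zone. On a joint eigenspace of $\iota$, $\pa_\phi$ and $-\Delta=\lambda$ we obtain a scalar equation. It is elliptic on $\mathcal I'$, because $|Y|\les a\sqrt\lambda$. Its Green function is $O(\lambda^{-1/2}e^{-\sqrt\lambda|x-\tilde x|})$, and each derivative costs $\sqrt\lambda$. Therefore
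\begin{multline}\label{mid}
\|U\|_{H^{k+1}(\mathcal I)}+|U(\hf\pm)|_{k+1}+|U'(\hf\pm)|_k\\
\les\|f\|_{k-1}^{1/2}[f]^{1/2}+|j|_k+\|U\|_{H^1(\mathcal I')}+a\|U\|_{\cH^{k+1}}.
\end{multline}
For the traces we used $\sum_\lambda\lambda^{k-1}\sup_x|f_\lambda|^2\les\|f\|_{k-1}[f]$. If $f\in H^k(\mathcal I')$, the same Green function bounds $U$ in $H^{k+3/2}(\mathcal I)$ on each zone.

Multiplying the equation by $U$ gives
\[
\int\big(h|U'|^2+|\Lambda U|^2\big)=\la j,U(\hf+)\ra-\int\la f,U\ra-2\int c\la U',Y_\psi U\ra .
\]
The last term is $O(a)\|U\|_{\cH^{k+1}}^2$. This controls $\|U\|_{H^1(\mathcal I')}$. We apply \eqref{scri} and \eqref{hor} to cutoffs of $U'$, and estimate the commutators by \eqref{mid}. The purely angular derivatives follow from $\Delta U=f-(hU')'-2cY_\psi U'$. For small $a$ this proves the estimate, except for $U(0)$.

\emph{Step 4: the trace on $\mathscr I^+$.} Let $\zeta_1(x)$ equal $1$ near $0$ and be supported in $x<\hf$. Apply $\Lambda^k$ to the equation and multiply by $\zeta_1\Lambda^kU'$. This gives
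\begin{multline}\label{trace}
|U(0)|_{k+1}^2\les\|x^{1/2}\Lambda^kU'\|^2_{L^2(x<1/2)}+\|U\|^2_{H^{k+1}(\operatorname{supp}\zeta_1')}\\
+a\|U\|^2_{\cH^{k+1}}+\Big|\int\zeta_1\la\Lambda^kf,\Lambda^kU'\ra\Big| .
\end{multline}
After an integration by parts in $x$, the last term is $\les[f]\,(|U(0)|_{k+1}+\|U\|_{k+1})$.

\emph{Step 5: existence and uniqueness.} Uniqueness follows from the estimates at a lower order, where the computations are justified for $U\in\cH^{k+1}$. For existence, project onto the eigenspaces of $-\Delta$ below some level, of total dimension $n$. The estimates hold uniformly for the projected system. By density we may take $f$ smooth and constant near $x=0$. Then $\Delta^{-1}f$ is a particular solution there.

Near $x=1$ the system has a regular singular point, and its smooth solutions form an $n$-dimensional affine space. Near $x=0$ there is also an $n$-dimensional space of homogeneous solutions lying in every $\cH^k$. On the kernel of $\omega\pa_\phi$ they are the solutions which behave like $x^l$, where $l(l+1)=\lambda$ and $l>\hf$. On the complement, $Y_\psi(0)$ is invertible, so each value of $U(0)$ determines a formal power series solution. We sum it and correct the flat remainder by integrating twice from $x=0$. This is a contraction on $x^lL^\infty$ for large $l$, because $\pa_x+2h^{-1}Y_\psi$ has a unitary propagator.

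The $2n$ matching conditions are uniquely solvable by the a priori estimate. It remains to pass to a weak limit as $n\to\infty$.
\end{proof}

\subsection{The Maxwell operator}
Let $\cX^k$ be the space of pairs $z=(A,p)$ such that $A,p,p'$ are continuous, $p(0)=0$, and the following norm is finite:
\begin{multline*}
\|z\|_{\cX^k}=\|A\|_{\cH^{k+1}}+\|p\|_{\cH^{k+1}}+\|p'\|_{\cH^k}+\omega\|\pa_\phi A'\|_{\cH^{k-1}}\\
+|A(0)|_{k+1}+|A(\hf)|_{k+1}+|p'(0)|_k .
\end{multline*}
Define $\cL_\psi z=(J,Q,j_0,j_1)$ by
\begin{align*}
J&=(hA')'+2cY_\psi A'-c\,dp'-d^*dA,& j_0&=(p'-\dv A)(0),\\
Q&=p''+c\dv A',& j_1&=hA'(\hf-)-hA'(\hf+)+2(Y_\psi A-dp)(\hf).
\end{align*}
Let $\cY^k$ be the space of data with the norm $\|J\|_{\cH^k}+\|\nabla Q\|_{k-1}+|j_0|_k+|j_1|_k$.

\begin{lemma}\label{lemmax}
For data in $\cY^k$ there is a unique solution in $\cX^k$. The solution operator $G:\cY^k\to\cX^k$ is uniformly bounded.
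\end{lemma}
\begin{proof}
Let $q=\int_0^xQ$. The equation for $Q$ and the continuity of $A$ and $p'$ mean that
\begin{equation}\label{rec1}
A=U+d\chi_c,\qquad p'=q-c\dv U,\qquad U(\hf+)=\iota U(\hf-),
\end{equation}
for a one-form $U$ and two functions $\chi_{\pm1}$ on $S^2$. With the condition at $x=0$, these are
\begin{equation}\label{rec2}
d\chi_1=-2U^{\rm ex}(0)-d\Delta^{-1}j_0,\qquad d\chi_{-1}=d\chi_1+2U^{\rm ex}(\hf-).
\end{equation}
The equation for $J$ becomes the equation of Lemma \ref{lemwave} with $f=J+c\,dq$. Integrating its exact part over the outer zone gives
\begin{equation}\label{dp}
dp(x)=\Big(hA'+\int_0^x(2Y_\psi A'-J)\Big)^{\rm ex}.
\end{equation}
Hence the condition on $j_1$ becomes the second matching condition of Lemma \ref{lemwave}, with
\begin{equation}\label{jump}
j=j_1-2\int_0^{1/2}J^{\rm ex}+\Big\{4\int_0^{1/2}(Y_\psi A')^{\rm ex}-2Y_\psi A(\hf)\Big\}.
\end{equation}
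After an integration by parts, the term in braces is $O(a)\|z\|_{\cX^k}$ in $H^k(S^2)$.

If we omit this term, Lemma \ref{lemwave} and \eqref{rec1}, \eqref{rec2} give a unique solution. They bound all of its norm except $\|\nabla^{k+1}p\|_0$, which follows from \eqref{dp} and its analogue in the inner zone. A Neumann series restores the omitted term.
\end{proof}

\subsection{The linearization at the static solutions}
Let $y\in\cN$. In \eqref{E1} we will use the current
\begin{equation}\label{current}
\cC=\tilde\mu_0\,\zeta\,\Pi_A\pa_\phi A+\sum_{i=1}^N\tilde\mu_i\,\Pi_Ak_i,\qquad\tilde\mu_i=\mu_i(y)+\lambda_i .
\end{equation}
For $a=\omega=0$ and $\lambda=0$, the pair $(B,0)$ solves \eqref{E1}--\eqref{match}. Write the linearization in $z$ of \eqref{Eexp}, \eqref{match} at this solution as $\cL_0+P_y$. For $y\in\cS$,
\[
P_yz=\Big(2c[p,B']-c[B,p']+P^1A,\ \ c[B\cdot A']+c[A\cdot B'],\ \ 0,\ \ -2[B,p](\hf)\Big).
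\]
Here $P^1$ is a first order angular operator whose coefficients are $O(x)$. The operator $P_y:\cX^k\to\cY^k$ is bounded and depends continuously on $y$. By \eqref{hardy}, the part of the norm of $P_yz$ coming from $x\le\varepsilon$ is $O(\varepsilon^{1/2})\|z\|_{\cX^k}$.

\begin{lemma}\label{lemcomp}
For $y\in\cS$, $0\le t\le1$, and $a$ and $\psi$ small,
\[
\|\mathbf f\|_{\cY^k}\les\|(1+tP_yG)\mathbf f\|_{\cY^k}+\|G\mathbf f\|_0 .
\]
In particular $1+P_yG$ is Fredholm of index zero on $\cY^k$.
\end{lemma}
\begin{proof}
Otherwise there is a sequence along which $a\to0$, $\psi\to0$, $\|\mathbf f\|_{\cY^k}=1$, and the right side tends to zero. Let $z=-tGP_yG\mathbf f$, so that $z-G\mathbf f\to0$ in $\cX^k$. It suffices to show that $P_yz\to0$, since then $\mathbf f\to0$.

Let $U,q,f,j$ be associated with $z$ as in Lemma \ref{lemmax}. All of them tend weakly to zero. Since
\[
[B\cdot A']+[A\cdot B']=[B\cdot A]'+2[A\cdot B'],
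\]
the function $q$ is bounded in $\cH^{k+1}$. Thus $f$ is bounded in $\cH^k$. Also $x^{-1/2}\Lambda^kf$ is bounded in $L^2$, because $B$ and $p$ vanish at $x=0$. By Step 3 above and Rellich's theorem, $U\to0$ in $H^{k+1}(\mathcal I)$ for every $\mathcal I\Subset(0,1)$.

All the terms on the right of \eqref{trace} now tend to zero. So $|U(0)|_{k+1}\to0$, and $|d\chi_1|_{k+1}\to0$ by \eqref{rec2}. By \eqref{rec1}, $\nabla A$ and $p'$ tend to zero in $H^k(\varepsilon<x<\hf)$. By compactness, $p\to0$ in $H^k(x>\varepsilon)$ and $|p(\hf)|_k\to0$. Hence the outer part of $P_yz$ and its last component tend to zero. Then \eqref{jump} gives $|j|_k\to0$. By \eqref{mid} we get $|U(\hf\pm)|_{k+1}\to0$, and so $|d\chi_{-1}|_{k+1}\to0$.

Near the horizon, apply the second estimate of \eqref{hor} to a cutoff of $U'$, and use the equation for $\Lambda^{k+1}U$. We obtain
\[
\limsup\|\nabla U\|_{H^k(\mathsf y<\mathsf y_1/2)}\les\mathsf y_1^{1/2}.
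\]
As $\mathsf y_1$ is arbitrary, $\nabla A$ and $p'$ tend to zero in $H^k$ on the inner zone. Thus $P_yz\to0$.

The map $G:\cY^k\to L^2$ is compact. So the operators $1+tP_yG$ are semi-Fredholm, and their index is that of the identity.
\end{proof}

We identify $k_i$ with $(k_i,0,0,0)\in\cY^k$ and consider
\begin{equation}\label{aug}
(\cL_\psi+P_y)z-\sum_{i=0}^N\lambda_ik_i=\mathbf f .
\end{equation}
Let $\mathscr K_y$ be the space of solutions $(z,\lambda)$ for $a=\omega=0$ and $\mathbf f=0$.

\begin{proposition}\label{proplin}
For $y$ near $\cS$, the space $\mathscr K_y$ has dimension $N+1$ and depends continuously on $y$. For $a$ and $\psi$ small, \eqref{aug} has a unique solution orthogonal to $\mathscr K_y$ in $L^2\times\R^{N+1}$, and
\[
\|z\|_{\cX^k}+|\lambda|\les\|\mathbf f\|_{\cY^k}.
\]
\end{proposition}
\begin{proof}
Let $y\in\cS$ and $(A,p,\lambda)\in\mathscr K_y$. The linearization of $\cK$ vanishes at $x=0$, because $p(0)=0$. By the linearization of Lemma \ref{lemflux}, it vanishes everywhere:
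\[
h\big(\dv_BA'+[A\cdot B']\big)=c\Delta_Bp .
\]
With the linearization of \eqref{E2}, this gives $hp''+\Delta_Bp=0$. So $p(1)=0$. The function $x\mapsto|p(x)|_0^2$ is convex and vanishes at both ends. Hence $p=0$.

At $x=0$ we now have $\dv A=0$ and $d^*dA=0$, so $A(0)=0$. By Hardy's inequality, $A$ has the decay of Lemma \ref{lemends}(1). It solves the linearized static equations with the source $\sum\lambda_ik_i$. By symmetry, this source is orthogonal to all Jacobi fields.

Let $n$ be the dimension of the space of Jacobi fields modulo gauge. If $\lambda=0$, then $A$ is a Jacobi field, and our gauge conditions show that it is pure gauge only if $A=0$. So the kernel of $1+P_yG$ has dimension at most $n$. By Lemma \ref{lemcomp}, so has its cokernel. By the previous paragraph and Proposition \ref{static}(3), the $k_i$ span a subspace of dimension at least $n$ in the cokernel. Thus \eqref{aug} is solvable for $a=\omega=0$, and $\dim\mathscr K_y=N+1$.

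With the $N+1$ orthogonality conditions the problem has index zero. Suppose that the estimate fails along a sequence with $a\to0$ and $\psi\to0$, and normalize $\|\cL_\psi z\|_{\cY^k}+|\lambda|=1$. Any weak limit lies in $\mathscr K_y$ and is orthogonal to it, so it vanishes. This contradicts Lemma \ref{lemcomp}. The result extends to $y$ near $\cS$ by continuity in the operator norm.
\end{proof}

\section{The proof of Theorem \ref{main}}\label{sec4}
Fix $k$ large, and a small relatively compact neighborhood $\mathcal U$ of $\cS$ in $\cN$.

\subsection{The problem with a current}
\begin{proposition}\label{propnl}
Let $a>0$ be small, $y\in\overline{\mathcal U}$ and $0\le\omega\le\Omega_H$. Then \eqref{E1}--\eqref{match}, with the current \eqref{current}, has a solution $A$, $\Phi=\omega\psi+p$, such that
\begin{equation}\label{small}
\|(A-B,p)\|_{\cX^k}+|\psi|_{k+1}+|\lambda|\les a .
\end{equation}
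The numbers $\tilde\mu_i$ are continuous functions of $(y,\omega)$.
\end{proposition}
\begin{proof}
At $x=0$ we have $\rho=p'$ and $\beta=-\omega(\pa_\phi A+d_A\psi)$. Therefore
\[
\cK(0)=\omega\kappa\big(\pa_\phi(p'-\dv A)-\Delta\psi-\cQ\big).
\]
Here $\cQ$ is a polynomial in $A,\nabla A,\psi,\nabla\psi,p'$ at $x=0$, whose terms are at least quadratic, or linear with a factor $a$. Let $\bar\cQ$ be its average in $\phi$. We impose
\begin{equation}\label{bc}
(p'-\dv A)(0)=\pa_\phi^{-1}(\cQ-\bar\cQ),\qquad\psi=-\Delta^{-1}\bar\cQ .
\end{equation}
By Lemma \ref{lemflux}, equation \eqref{E3} then follows from the others.

Let $z=(A-B,p)$. Equations \eqref{Eexp}, \eqref{match} and the first condition in \eqref{bc} take the form \eqref{aug}, with $\mathbf f=\mathbf f(z,\lambda,\psi)$. Let $\varrho\le1$ be the left side of \eqref{small}. We claim that
\[
\|\mathbf f\|_{\cY^k}\les a+\varrho^2,\qquad|\Delta^{-1}\bar\cQ|_{k+1}\les(a+\varrho)\varrho,
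\]
with Lipschitz constants $O(a+\varrho)$, and that the same holds with $k-1$ in place of $k$.

Indeed, the error made by $(B,0)$ is $O(a)$ because $B'\in\cH^{k+1}$. Apart from the term $Y_\psi A'$ in $\cL_\psi$, the derivative $A'$ occurs in the lower order terms of the first equation only through $hA'$ and $[p,A']=[p/x,xA']$. These are controlled by \eqref{hardy}. The remaining terms of that equation are products of elements of $\cH^k$, or come from $\cC$, which is a smooth map from $H^{k+1}$ to $H^k$ on its support. In the second equation, $[A\cdot A']$ and $\cR_2$ are estimated in $\|\cdot\|_k$. The boundary terms are estimated with the traces in the norm of $\cX^k$, using $B(0)=0$.

We iterate. Given $(z,\lambda,\psi)$, solve \eqref{aug} with $\cL_\psi$ and $\mathbf f(z,\lambda,\psi)$ by Proposition \ref{proplin}, and define the new $\psi$ by \eqref{bc}. This preserves a ball $\varrho\le Ca$. In this ball, the term $\omega\|\pa_\phi A'\|_{\cH^{k-1}}$ of the norm gives
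\[
\|(\cL_{\psi_1}-\cL_{\psi_2})z\|_{\cY^{k-1}}\les a\,|\psi_1-\psi_2|_k .
\]
So the iteration contracts in $\cX^{k-1}\times\R^{N+1}\times H^k$, and it has a unique fixed point in the ball. Continuity in $(y,\omega)$ follows from uniqueness and weak compactness. The construction commutes with rotations and constant gauge transformations, so the $\tilde\mu_i$ do not depend on the representative $B$.
\end{proof}

\subsection{Choice of $\omega$}
\begin{proposition}\label{propomega}
For small $a>0$ there is $(y,\omega)\in\mathcal U\times[0,\Omega_H]$ such that all the $\tilde\mu_i$ vanish. For this solution $\Omega_H-\omega\les a^3$ and $\cP\les a^4$. Moreover $\cP=0$ if and only if $\omega=\Omega_H$.
\end{proposition}
\begin{proof}
Let $\tilde\mu=(\tilde\mu_1,\dots,\tilde\mu_N)=\mu+O(a)$. Where $\tilde\mu=0$, Lemma \ref{lemflux} gives
\[
\cJ(0)-\cJ(1)=\tilde\mu_0\int\zeta\,|\Pi_A\pa_\phi A|^2 ,
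\]
and the integral is positive by Proposition \ref{static}(3).

If $\omega=0$, then $\beta$ and $\Phi$ vanish at $x=0$. So $\cJ(0)=0$, while $\cJ(1)\ge0$ by \eqref{flux}. Hence $\tilde\mu_0\le0$.

If $\omega=\Omega_H$, then $\cJ(0)\ge0$ and $\beta(1)=0$ by \eqref{flux}. As $Y=0$ at $x=1$, this means $d_A\Phi=0$ there. So $\Phi(1)=0$ and $\cJ(1)=0$. Hence $\tilde\mu_0\ge0$.

Suppose that $(\tilde\mu,\tilde\mu_0)$ has no zero. Deform $\tilde\mu_0$ linearly to $\omega-\Omega_H/2$, and then $\tilde\mu$ to $\mu$. No zero appears on the boundary of $\mathcal U\times[0,\Omega_H]$. The final map has odd degree, which is a contradiction.

At a zero, $\cJ$ is constant. By \eqref{small} we have $A(0)=O(a)$ and $\beta(0)=O(a^2)$. So $\cJ=O(a^3)$ and $\cP=O(a^4)$. On the horizon, $\Pi_A\beta=(\Omega_H-\omega)\Pi_A\pa_\phi A$. If $\omega<\Omega_H$, then \eqref{flux} and Proposition \ref{static}(3) give $\cJ\gtrsim\Omega_H-\omega$. It follows that $\Omega_H-\omega\les a^3$, so $\omega>0$ and $\cP=\omega\cJ>0$. If $\omega=\Omega_H$, we have seen that $\cJ=0$.
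\end{proof}

\subsection{The radiation does not vanish}
\begin{proposition}\label{proprad}
If $k$ is large and $a$ is small, then $\cP>0$.
\end{proposition}
\begin{proof}
Suppose that $\cP=0$, so that $\omega=\Omega_H$. We work in the outer zone, where $\omega-\Omega\ge\omega/2$. We will show that $W=A_\perp$ vanishes near $x=0$.

\emph{Step 1: vanishing to high order.} At $x=0$ we have $\pa_\phi A+d_A\psi=0$. Averaging in $\phi$ gives $d\psi=0$. So $\psi=0$ and $\pa_\phi A(0)=0$, and \eqref{E3} gives $\pa_\phi p'(0)=0$. Hence $W$ and $p_\perp'$ vanish at $x=0$. They are $O(x^{1/2})$, with $k-3$ derivatives in $D$ and $\nabla$.

Every term in the perpendicular part of \eqref{Eexp} contains a perpendicular factor. With $q=p_\perp'+\dv W$, this part reads
\begin{gather}
(hW')'+2YW'-dp_\perp'-d^*dW=J,\label{perp1}\\
q'=-[A_\parallel\cdot W']-[W\cdot A_\parallel']+a(\cR_2)_\perp .\label{perp2}
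\end{gather}
Here $J$ is a combination of $W$, $\nabla W$, $xW'$, $p_\perp'$, $p_\perp/x$ and $a\nabla p_\perp$ with bounded coefficients.

The operator $Y$ is invertible on odd modes. Suppose that $W$ and $p'_\perp$ are $O(x^l)$. Then \eqref{perp1} gives $W'=O(x^l)$, and \eqref{perp2} gives $p_\perp''=O(x^l)$. We gain one power of $x$ at the cost of three derivatives. So $W$ and its first two derivatives vanish at $x=0$ to an order which tends to infinity with $k$.

\emph{Step 2: a closed inequality.} Let $s=\int_x^{1/2}h^{-1/2}dx$, so that $x$ is comparable to $e^{-s}$. For a nondecreasing function $\varphi(s)$, let $\|f\|_*=\|e^\varphi f\|_{L^2(ds\,d\mathrm{vol}_\gamma)}$. The operators $f\mapsto x^{-1}\int_0^xf$ and $f\mapsto\int_0^xx^{-1/2}f$ are bounded for this norm, uniformly in $\varphi$. Put
\[
\cW=\|W\|_*+\|\nabla W\|_*+\|xW'\|_*,\qquad\Xi=\int_0^x*dW .
\]
Integrate \eqref{perp1} from $0$ and take its exact and coexact parts. Integrate \eqref{perp2} from $0$, and integrate by parts the terms containing $W'$, $p'_\perp$ and $*dW=\Xi'$. Since $A_\parallel'$ and $\nabla A_\parallel'$ are $O(x^{-1/2})$, we find
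\begin{align*}
\|\nabla p_\perp\|_*+\|\nabla\Xi\|_*&\les\cW+\|J\|_*,\\
\|\nabla q\|_*&\les\cW+a\big(\|\nabla p_\perp\|_*+\|\nabla\Xi\|_*\big),\\
\|J\|_*&\les\cW+\|\nabla q\|_*+a\|\nabla p_\perp\|_* .
\end{align*}
For small $a$ it follows that $\|(hW')'+2YW'+\Delta W\|_*=\|J+dq\|_*\les\cW$.

Let $\tilde W=\exp(\int_{1/2}^xh^{-1}Y)W$, which is a rotation of $W$ on each sphere. Let $K=-Y^2/h$ and $L=\pa_s^2+K+\Delta$. The last inequality becomes
\begin{equation}\label{ineq}
\|L\tilde W\|_*\le C_0\big(\|\pa_s\tilde W\|_*+\|\Lambda\tilde W\|_*+\|K^{1/2}\tilde W\|_*\big).
\end{equation}
The constant $C_0$ involves only a fixed number of derivatives of the solution. By \eqref{small} it can be taken independent of $k$ and $a$. On odd modes we have $K\gtrsim\omega^2e^{2s}$ and $K_s\ge K/2$.

\emph{Step 3: a Carleman estimate.} Let $\tau\ge\tau_0\ge10$ and $s_1>1$. Choose $\varphi$ with $\varphi(0)=0$, such that $\mathsf g=\varphi_s$ equals $\tau(1-\hf e^{-s})$ for $s\le s_1$ and $\tau_0$ for $s\ge s_1+1$. In between we require $\mathsf g\ge\tau_0/2$ and $|\mathsf g_s|\le\mathsf g^2/2$, with derivatives bounded independently of $s_1$.

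On a mode with $-\Delta=\lambda$ we have $e^\varphi Le^{-\varphi}=L_1+L_2$, where $L_1=\pa_s^2+\mathsf g^2+K-\lambda$ and $L_2=-2\mathsf g\pa_s-\mathsf g_s$. For $f$ compactly supported in $s>0$, integration by parts gives
\begin{multline*}
\|(L_1+L_2)f\|^2=\|L_1f\|^2+4\int(\mathsf g^2+\mathsf g_s)|f_s|^2\\
+\int\big(2\mathsf gK_s+4\mathsf g^2\mathsf g_s-\mathsf g_{sss}+\mathsf g_s^2-2(\mathsf g\mathsf g_s)_s\big)|f|^2 .
\end{multline*}
Take $\tau$ large depending on $\tau_0$ and $\omega$, and then $s_1$ large. The last coefficient is then $\gtrsim\mathsf gK+\tau^3e^{-s}1_{s\le s_1}$. This in turn is $\gtrsim\tau_0(\mathsf g^2+K)$: use the second term if $e^s\le\tau/\tau_0$, and the first term otherwise. Also
\[
\lambda\|f\|^2\le\|L_1f\|\,\|f\|+\int(\mathsf g^2+K)|f|^2 .
\]
Summing over the odd modes, we obtain, with an absolute constant,
\[
\|\pa_sv\|_*+\|\Lambda v\|_*+\|K^{1/2}v\|_*\les\tau_0^{-1/2}\|Lv\|_* .
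\]

Fix $\tau_0$ large compared with $C_0^2$. Then fix $k$ so large that, by Step 1, the estimate applies to $v=\zeta_2\tilde W$. Here $\zeta_2=0$ near $s=0$ and $\zeta_2=1$ for $s\ge1$. By \eqref{ineq} we get $\|\Lambda v\|_*\le Ce^{\varphi(1)}$, with $C$ independent of $\tau$ and $s_1$. Let $s_1\to\infty$ and then $\tau\to\infty$. It follows that $W=0$ for $s>1$.

If this happened for a sequence $a\to0$, a subsequence of the solutions would converge to a static solution $B$ with $y\in\cS$. This $B$ would be parallel to $\tau_1$ on an open set, which contradicts Proposition \ref{static}(3).
\end{proof}

\subsection{End of the proof}
We have constructed a solution of \eqref{YM} which is invariant under $\pa_t+\omega\pa_\phi$ and is of class $H^{k+1}_{\rm loc}$ in each zone, up to $x=\hf$ and up to $\mathscr H^+$. Near $x=\hf$ we change the gauge so that $\cA(\pa_r)=0$ in Boyer-Lindquist coordinates, by integrating from $x=\hf$. This preserves the invariance. By \eqref{match}, the new potential and its first $r$-derivative are continuous. The hypersurface is not characteristic, so the equations show that the higher derivatives match as well. For $k$ large the solution is of class $C^n$.

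Statements (1) and (4) follow from Propositions \ref{propomega} and \ref{proprad}, after restoring the unit of length. Statement (3) follows from \eqref{energy} and the invariance.

Finally, suppose that $\cA$ is stationary up to gauge. Then it is also axisymmetric up to gauge. It is irreducible, being close to $B$, so the compensating gauge generator is unique. This generator is therefore admissible and invariant under $\pa_t+\omega\pa_\phi$. Hence $\Pi_A\pa_\phi A=0$, which contradicts Proposition \ref{static}(3). This proves (2). \qed

\appendix
\section{Proof of Lemma \ref{lemends}}\label{app}
Write the connection as $A+f\,ds$, with $b$ in the slice. The constraint is $\Delta_Af=[b\cdot b_s]$. It determines $f$ as an analytic function of $b$ which vanishes to second order. The remaining equation then takes values in $\ker\dv_A$, so it is equivalent to its projection on the slice:
\[
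L_Tb:=w^{-1}(wb_s)_s-\operatorname{Hess}V\,b=N_T(b).
\]
On unit intervals, $N_T$ is analytic from $H^{10}$ to $H^8$ and vanishes to second order, uniformly in $T$. Near $s=-T$ we regard $b$ as a radial function on a disc with radial variable $s+T$, and we take the Sobolev norms on the product of this disc with $S^2$. There $w^{-1}\pa_sw\pa_s$ is the Laplacian of a smooth metric. Smooth radial functions are the smooth functions of $x$.

\emph{The linear problem.} On the part of the slice where $\operatorname{Hess}V\ge2$, multiply by $we^{2\varepsilon s}b$. For $\tilde b=e^{\varepsilon s}b$ with zero Dirichlet data, this gives the form
\[
\int w\big(\|\tilde b_s\|^2+\la(\operatorname{Hess}V-\varepsilon^2)\tilde b,\tilde b\ra\big)ds,
\]
which is coercive for $|\varepsilon|\le1$. With elliptic regularity, the Dirichlet problem is uniformly invertible from $e^{\delta s}H^{10}$ to $e^{\delta s}H^8$ for $|\delta-\hf|\le1$, on either end.

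On $\cV$ we have an ordinary differential equation whose characteristic roots, for $T=\infty$, are $\hf\pm i\nu$. Its coefficients differ from constants by $O(e^{-s-T})$ for $s\ge1-T$. Integration from the left end, with zero data, is uniformly bounded on the weighted spaces with $\delta>\hf$.

The solution which is regular at the horizon is a function $\mathsf u(s+T)$, with $\mathsf u(0)\neq0$. We normalize it so that $\mathsf u(s)=e^{s/2}(\cos(\nu s-\vartheta_0)+O(e^{-s}))$. Choose $\nu T-\vartheta_0\in2\pi\mathbb Z$ and put
\[
b_{{\rm lin},T}=e^{-T/2}\mathsf u(s+T)\xi=e^{s/2}\big(\cos\nu s+O(e^{-s-T})\big)\xi .
\]

\emph{The inner end.} Write $b=b_{\rm lin}+b_{\rm rem}$ or $b=b_{{\rm lin},T}+b_{\rm rem}$, with $b_{\rm rem}\in e^{3s/4}H^{10}$. For $T<\infty$ we require that the $\cV$-component of $b_{\rm rem}$ vanishes at $s=-T$. The nonlinear term is $O(e^s)$, so it lies in $e^{3s/4}H^8$. The map $(\xi,b_{\rm rem})\mapsto(L_Tb,b(0))$ is uniformly invertible. The analytic implicit function theorem now gives the solutions and their nondegeneracy, on a ball independent of $T$.

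For $T=\infty$ the remainder lies in $e^{\delta s}H^{10}$ for every $\delta<1$. Cutting it off at $s=-T/2$ gives an approximate solution for finite $T$, with an exponentially small error. This proves uniform convergence on a complex ball, and Cauchy's estimates give convergence in $C^1$. The $\cV$-component of $b(-T)$ is $e^{-T/2}\mathsf u(0)\xi$, which proves (3).

For the last statement of (2), use weights $-\hf\le\delta<\hf$ and prescribe the Cauchy data of the $\cV$-component at $s=0$. This linear problem is invertible for all these weights. Hence a small bounded solution is $O(e^{\delta s})$ for every $\delta<\hf$. Then $N_\infty(b)\in e^{3s/4}H^8$, and the expansion follows.

\emph{The outer end.} Apply the implicit function theorem with $\delta=-\hf$. The decaying modes of $L_\infty$ are $e^{-ls}$ with $l\ge1$. The nonlinearity is quadratic, and $L_T-L_\infty$ has coefficients $O(e^{-s})$. We obtain first $b=O(e^{-(1-\varepsilon)s})$, and then $b=e^{-s}b_1+O(e^{-(2-2\varepsilon)s})$. Interior regularity gives the same bounds for all derivatives. \qed

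\begin{thebibliography}{BGLS}
\bibitem[AS]{AS} S. Alexakis, V. Schlue, \emph{Non-existence of time-periodic vacuum space-times}, J. Differential Geom. 108 (2018).
\bibitem[AB]{AB} L. Andersson, P. Blue, \emph{Uniform energy bound and asymptotics for the Maxwell field on a slowly rotating Kerr black hole exterior}, J. Hyperbolic Differ. Equ. 12 (2015).
\bibitem[BGLS]{BGLS} M. Baryakhtar, M. Galanis, R. Lasenby, O. Simon, \emph{Black hole superradiance of self-interacting scalar fields}, arXiv:2011.11646.
\bibitem[BRZ]{BRZ} P. Bizo\'n, A. Rostworowski, A. Zengino\u{g}lu, \emph{Saddle-point dynamics of a Yang-Mills field on the exterior Schwarzschild spacetime}, Class. Quantum Grav. 27 (2010), arXiv:1005.1708.
\bibitem[BZ]{BZ} R. Blandford, R. Znajek, \emph{Electromagnetic extraction of energy from Kerr black holes}, Mon. Not. R. Astron. Soc. 179 (1977).
\bibitem[BN]{BN} R. Brandt, F. Neri, \emph{Stability analysis for singular non-abelian magnetic monopoles}, Nucl. Phys. B 161 (1979).
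\bibitem[BFM]{BFM} P. Breitenlohner, P. Forg\'acs, D. Maison, \emph{Static spherically symmetric solutions of the Einstein-Yang-Mills equations}, Comm. Math. Phys. 163 (1994).
\bibitem[CS]{CS} P. Chru\'sciel, J. Shatah, \emph{Global existence of solutions of the Yang-Mills equations on globally hyperbolic four dimensional Lorentzian manifolds}, Asian J. Math. 1 (1997).
\bibitem[DR1]{DR1} M. Dafermos, I. Rodnianski, \emph{The red-shift effect and radiation decay on black hole spacetimes}, Comm. Pure Appl. Math. 62 (2009).
\bibitem[DR2]{DR2} M. Dafermos, I. Rodnianski, \emph{A new physical-space approach to decay for the wave equation with applications to black hole spacetimes}, XVIth International Congress on Mathematical Physics (2010).
\bibitem[DRS]{DRS} M. Dafermos, I. Rodnianski, Y. Shlapentokh-Rothman, \emph{Decay for solutions of the wave equation on Kerr exterior spacetimes III}, Ann. of Math. 183 (2016).
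\bibitem[EM]{EM} D. Eardley, V. Moncrief, \emph{The global existence of Yang-Mills-Higgs fields in 4-dimensional Minkowski space I, II}, Comm. Math. Phys. 83 (1982).
\bibitem[GH]{GH} S. Ghanem, D. H\"afner, \emph{The decay of the $SU(2)$ Yang-Mills fields on the Schwarzschild black hole for spherically symmetric small energy initial data}, arXiv:1604.04477.
\bibitem[HH]{HH} D. H\"afner, C. Huneau, \emph{Instability of infinitely many stationary solutions of the $SU(2)$ Yang-Mills fields on the exterior of the Schwarzschild black hole}, arXiv:1612.06596.
\bibitem[Hi]{Hi} P. Hintz, \emph{Nonlinear stability of subextremal Kerr black holes}, arXiv:2606.28253.
\bibitem[KS]{KS} S. Klainerman, J. Szeftel, \emph{Kerr stability for small angular momentum}, Pure Appl. Math. Q. 19 (2023).
\bibitem[KK]{KK} B. Kleihaus, J. Kunz, \emph{Static black hole solutions with axial symmetry}, Phys. Rev. Lett. 79 (1997).
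\bibitem[KK2]{KK2} B. Kleihaus, J. Kunz, \emph{Rotating hairy black holes}, Phys. Rev. Lett. 86 (2001).
\bibitem[Lo]{Lo} S. {\L}ojasiewicz, \emph{Ensembles semi-analytiques}, IH\'ES lecture notes (1965).
\bibitem[Ma]{Ma} A. Marini, \emph{Dirichlet and Neumann boundary value problems for Yang-Mills connections}, Comm. Pure Appl. Math. 45 (1992).
\bibitem[Mo]{Mo} G. Moschidis, \emph{Superradiant instabilities for short-range non-negative potentials on Kerr spacetimes and applications}, J. Funct. Anal. 273 (2017).
\bibitem[PT]{PT} W. Press, S. Teukolsky, \emph{Floating orbits, superradiant scattering and the black-hole bomb}, Nature 238 (1972).
\bibitem[Ra]{Ra} J. R{\aa}de, \emph{On the Yang-Mills heat equation in two and three dimensions}, J. Reine Angew. Math. 431 (1992).
\bibitem[RW]{RW} S. Ridgway, E. Weinberg, \emph{Static black hole solutions without rotational symmetry}, Phys. Rev. D 52 (1995).
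\bibitem[SR]{SR} Y. Shlapentokh-Rothman, \emph{Exponentially growing finite energy solutions for the Klein-Gordon equation on sub-extremal Kerr spacetimes}, Comm. Math. Phys. 329 (2014).
\bibitem[Sm]{Sm} S. Smale, \emph{An infinite dimensional version of Sard's theorem}, Amer. J. Math. 87 (1965).
\bibitem[Sz]{Sz} J. Szeftel, \emph{Kerr stability in the full subextremal range}, arXiv:2609.40068.
\bibitem[Ta]{Ta} C. Taubes, \emph{Casson's invariant and gauge theory}, J. Differential Geom. 31 (1990).
\bibitem[Uh]{Uh} K. Uhlenbeck, \emph{Connections with $L^p$ bounds on curvature}, Comm. Math. Phys. 83 (1982).
\bibitem[VS]{VS} M. Volkov, N. Straumann, \emph{Slowly rotating non-abelian black holes}, Phys. Rev. Lett. 79 (1997).
\bibitem[We]{We} K. Wehrheim, \emph{Uhlenbeck compactness}, European Mathematical Society (2004).
\end{thebibliography}
\end{document}
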